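\documentclass{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{lemmaa}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{subsec}[thm]{}
\newenvironment{point}[1]{\begin{subsec}\textbf{#1.}\ }{\end{subsec}}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Or}{\operatorname{Or}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
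\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ul}{\underline}

\title{Hypercomplete spaces, ordinal sums, and property C}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{18N60; 54F45, 55M10, 55N30}
\keywords{hypercomplete $\infty$-topos, ordinal sum, property C,
stable cohomotopy dimension, weakly infinite-dimensional compactum}

\begin{document}

\begin{abstract}
We show that the $\infty$-topos of sheaves on a paracompact Hausdorff space
is hypercomplete if and only if the space has property~C, by resolving each
$\infty$-connective sheaf by an infinite ordinal sum of open covers. It follows
that a product of two hypercomplete $\infty$-topoi need not be hypercomplete.
We also construct a compactum over which sheaves of spectra are hypercomplete,
but sheaves of spaces are not. It is weakly infinite-dimensional, and has
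infinite covering dimension and stable cohomotopy dimension at most two.
\end{abstract}

\maketitle

\section{Introduction and summary}\label{sintro}

Many arguments about sheaves of sets on a topological space $X$ end by passing
to stalks. For sheaves of \emph{spaces}, defined by descent along open covers,
this last step is not always available: a map may be an equivalence on every
stalk without being an equivalence. The space $X$ is called
\emph{hypercomplete} when this does not happen.

One can always force Whitehead's theorem to hold, by imposing descent for
hypercovers, but this comes at a price: for instance, proper base change may be
lost (see \cite[\S 6.5.4]{HTT}, and \cite{ABFJ} for the relation between the
two kinds of descent). It is therefore a basic problem to decide over which
spaces the two theories agree.

Several classes of spaces are known to be hypercomplete: they include the
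paracompact spaces of finite covering dimension \cite[\S 7.2]{HTT}, the spectral
spaces of finite Krull dimension \cite{CM}, and the CW complexes \cite{Ho}. On
the other side there are the non-Hausdorff example of \cite{DHI} and the Hilbert
cube \cite[\S 6.5.4]{HTT}. We know of no earlier criterion which is both
necessary and sufficient, even for compact metrizable spaces.

In this paper we solve the problem for all paracompact Hausdorff spaces and all
locally compact Hausdorff spaces. We also show that the answer changes if spaces
are replaced by spectra: call $X$ \emph{stably hypercomplete} if every sheaf of
spectra on $X$ with zero stalks is zero.

\begin{point}{Three conditions from dimension theory}\label{sthree}
The answers are expressed in terms of the following classical notions.
\begin{enumerate}
\item[(a)] A space $X$ has \emph{property C} if for every sequence
$(\cU_n)_{n\geq 0}$ of open covers there are families $\cV_n$ of pairwise
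disjoint open sets, such that each member of $\cV_n$ lies in a member of
$\cU_n$, and $\bigcup_n\cV_n$ covers $X$ (see \cite{Ha,AG}).
\item[(b)] It is \emph{weakly infinite-dimensional} if for every sequence of
pairs $(Z_n,Z'_n)$ of disjoint closed sets there are closed sets $P_n$,
separating $Z_n$ from $Z'_n$, with $\bigcap_n P_n=\emptyset$. Otherwise it is
\emph{strongly infinite-dimensional}.
\item[(c)] A compact space $X$ has \emph{stable cohomotopy dimension} $\leq d$
if the \v{C}ech stable cohomotopy groups $\pi_s^n(X,Z)$ vanish for all closed
$Z\subseteq X$ and all $n>d$. \emph{Integral cohomological dimension} is defined
in the same way, using \v{C}ech cohomology.
\end{enumerate}
Among metrizable spaces, the countable-dimensional ones have property C, and
those with property C are weakly infinite-dimensional \cite{AG}.
\end{point}

\begin{point}{Main results}\label{smain}
Our first theorem describes the hypercomplete spaces.

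\begin{thma}
\ \begin{enumerate}
\item[(a)] A paracompact Hausdorff space is hypercomplete if and only if it has
property C.
\item[(b)] A locally compact Hausdorff space is hypercomplete if and only if
each of its compact subspaces has property C.
\end{enumerate}
\end{thma}
\noindent[See Theorem \ref{tmain} and Corollary \ref{clc}.]

\begin{thmb}
\ \begin{enumerate}
\item[(a)] A compact Hausdorff space with property C is stably hypercomplete,
and a stably hypercomplete one is weakly infinite-dimensional.
\item[(b)] There is a compact metrizable space which is stably hypercomplete but
not hypercomplete. Its stable cohomotopy dimension and its integral
cohomological dimension are at most $2$, and its covering dimension is infinite.
It is weakly infinite-dimensional, and does not have property C.
\end{enumerate}
\end{thmb}
\noindent[See Propositions \ref{pstable} and \ref{pwid}, and Theorem
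\ref{texample}.]

\smallskip
Theorem B(b) gives a negative answer to the question, usually attributed to
Nowak, whether stable cohomotopy dimension agrees with covering dimension on
compacta (see \cite{Dr2} for dimension with respect to generalized cohomology
theories). It also shows that Ancel's theorem \cite{An}, by which a compactum
with property C and finite integral cohomological dimension is
finite-dimensional, does not extend to weakly infinite-dimensional compacta. To
our knowledge both questions were open. A weakly infinite-dimensional compactum
without property C was announced earlier by Borst \cite{Bo}, and we claim no
priority for that statement on its own.

As an application of Theorem A, we show that hypercomplete $\infty$-topoi are
not closed under binary products (Theorem \ref{tproduct}).
\end{point}

\begin{point}{The method, and earlier work}\label{smethod}
Our resolution resembles that of Blanc and Paoli \cite{BP}. They use the ordinal sum
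to spread the single simplicial direction of a Kan complex over $n$ directions,
in each of which only a groupoid is needed. The contractible objects of their
theory are iterated \v{C}ech groupoids. We make a similar change of shape for a sheaf
with contractible stalks. Such a sheaf is described by a hypercover, in which
each cover depends on all the earlier ones. Over a paracompact space we replace
this by a sequence of ordinary covers of $X$, one for each direction
(Proposition \ref{presolve}). These can be refined independently of each other,
and property C is exactly what is then needed to find a section. Multi-simplicial
groupoids and their levelwise $\pi_0$, which also occur in \cite{BP}, appear in the
proof of Theorem B.

The closest earlier result to Theorem A is Uspenskij's selection theorem
\cite{Us}: a paracompact space has property C if and only if every set-valued map
on it with open graph and contractible values has a continuous selection. Our
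theorem is its counterpart for arbitrary sheaves of spaces, and the way in which
we use and produce disjoint refinements follows his. The use of joins to detect
local sections goes back to \v{S}varc \cite{Sv}, and the shrinking argument is
akin to \cite[\S 7.2.3]{HTT}.

The first infinite-dimensional compactum of finite integral cohomological
dimension is due to Dranishnikov \cite{Dr1}. Our inverse limit follows the method
of Dydak and Walsh \cite{DW} and Levin \cite{Le}, which rests on Miller's
theorem \cite{Mi}. What we add is to run it with the spaces
$QS^n=\Omega^\infty\Sigma^\infty S^n$. The fact which makes this possible is a
special case of a theorem of McGibbon \cite{McG}; we include a direct proof.
\end{point}

\begin{point}{Organization of the paper}
Section \ref{sres} constructs the resolution by open covers, and Section
\ref{sC} uses it to prove Theorem A. Section \ref{sspectra} treats sheaves of
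spectra, and Section \ref{sexample} constructs the compactum of Theorem B. The
application to products is in Section \ref{sappl}, along with some remaining
questions. An appendix supplies a descent lemma used in Section \ref{sC}.
\end{point}

\section*{Index of terminology and notation}

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
$\Sh(X)$, $\ul{K}$ & sheaves of spaces; constant sheaf on $K$ & \S\ref{nsheaves}\\
$\cB$ & the cozero sets of $X$ & \S\ref{sfacts}\\
$A\star B$ & join of two sheaves & \S\ref{djoin}\\
$A(\cU)$, $J(\cU)$ & sheaf of a cover; join of a sequence of covers & \S\ref{djoin}\\
$\Or_n$ & ordinal sum resolution & \S\ref{rordinal}\\
$\Gamma_E$ & sheaf of sections of a space over $X$ & \S\ref{lsections}\\
$\bS_U$, $\pi_s^n(X,Z)$ & sphere sheaf on $U$; stable cohomotopy & \S\ref{nspectra}\\
$e(f)$ & stable class of a map to a cube & \S\ref{deuler}\\
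$\overline{\pi}_0G$ & levelwise components of a multi-simplicial groupoid & \S\ref{lgroupoid}\\
$Y$, $K_n$ & a Moore space; a model of $QS^n$ & \S\ref{nY}
\end{tabular}
\end{center}

\section{Resolving a sheaf by open covers}\label{sres}

In this section we show that every sheaf with contractible stalks on a
paracompact space receives a map from one of a very special form.

\subsection{Sheaves on a space}

\begin{notation}\label{nsheaves}
We write $\Sh(X)$ for the $\infty$-topos of sheaves of spaces on $X$, and $1$ for
its terminal object. Limits and colimits of sheaves are taken in the
$\infty$-categorical sense. An open set $U$ is identified with the corresponding
subobject of $1$, and $\ul{K}$ is the constant sheaf on a space $K$. If
$i\colon Z\to X$ is a closed inclusion, we set
$\Gamma(Z,F):=\Gamma(X,i_*i^*F)$. The functor $i_*$ is fully faithful; it
preserves the stalks at points of $Z$, and gives the terminal stalk elsewhere.

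A space is \emph{$k$-connective} if it is non-empty and its homotopy groups
vanish below degree $k$, and a map is $k$-connective if its homotopy fibres are.
From now on, paracompact and compact spaces are assumed to be Hausdorff.
\end{notation}

\begin{point}{Standard facts}\label{sfacts}
We use the following results.
\begin{enumerate}
\item[(S1)] A map in $\Sh(X)$ is $\infty$-connective if and only if it is an
equivalence on all stalks \cite[Lemma A.3.9]{HA}. Thus $X$ is hypercomplete in
the sense of Section \ref{sintro} if and only if $\Sh(X)$ is a hypercomplete
$\infty$-topos.
\item[(S2)] Let $X$ be paracompact. Its cozero sets form a basis $\cB$, which
contains $X$ and is closed under finite intersections. Hence restriction
identifies $\Sh(X)$ with the sheaves on $\cB$ (cf.\ \cite[\S 6.4.5]{HTT}). Each
member of $\cB$ is an $F_\sigma$-set, and so is paracompact
\cite[Theorem 5.1.28]{En}.
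\item[(S3)] If $X$ is paracompact and $K$ is a CW complex, then
$\pi_0\Gamma(X,\ul{K})$ is the set $[X,K]$ of homotopy classes of maps
\cite[Theorem 7.1.0.1]{HTT}.
\item[(S4)] If $X$ is compact, then $\Gamma(X,-)$ preserves filtered colimits,
and for $U$ open we have $\Gamma(U,F)\simeq\lim_Z\Gamma(Z,F)$, where $Z$ ranges
over the compact subsets of $U$ \cite[\S 7.3.4]{HTT}. The same then holds for
sheaves of spectra.
\end{enumerate}
\end{point}

\subsection{Ordinal sums and joins}

\begin{defn}\label{djoin}
The \emph{join} $A\star B$ of two sheaves is the pushout of
$A\leftarrow A\times B\to B$. It is functorial in both variables, and is
preserved by inverse images. For a sequence of sheaves $A_0,A_1,\dotsc$ we form
the iterated joins
$$
A_0\star\dots\star A_n:=(A_0\star\dots\star A_{n-1})\star A_n~,
$$
and call their colimit the join of the sequence.

To a family $\cU=(U_i)_{i\in I}$ of open sets we associate the sheaf of sets
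$A(\cU):=\coprod_i U_i$. If $\cU=(\cU_n)_{n\geq 0}$ is a sequence of such
families, $J(\cU)$ denotes the join of the sheaves $A(\cU_n)$.
\end{defn}

\begin{remark}\label{rordinal}
To see the connection with \cite{BP}, recall that the ordinal sum resolution of a
simplicial set $K$ is
$$
(\Or_{n+1}K)_{p_0,\dotsc,p_n}=K([p_0]\oplus\dots\oplus[p_n])~.
$$
If $A_0,\dotsc,A_n$ are sets, a map from their simplicial join to $K$ is a
collection of maps
$$
A_{k_0}\times\dots\times A_{k_r}~\longrightarrow~K_r=(\Or_{r+1}K)_{0,\dotsc,0}
\qquad(k_0<\dots<k_r)~,
$$
under which omitting a factor corresponds to taking a face. The sources form the
augmented corner of the multiple \v{C}ech groupoid
$(p_0,\dotsc,p_n)\mapsto\prod_kA_k^{p_k+1}$, which is homotopically discrete in
the sense of \cite{BP} when the $A_k$ are non-empty. The targets form the
augmented corner of $\Or_{n+1}K$. Adding one more factor amounts to one more
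d\'ecalage; this is the inductive step of Proposition \ref{presolve}.
\end{remark}

\begin{lemma}\label{ljoin}
Let $\cU=(\cU_n)$ be a sequence of open covers of a space $X$.
\begin{enumerate}
\item[(a)] The stalks of $J(\cU)$ are contractible.
\item[(b)] If $X$ has property C, then $J(\cU)$ has a global section.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each stalk is the join of a sequence of non-empty sets. The inclusion of a
space in its join with a non-empty set is null-homotopic, so the colimit is
contractible.

(b) Choose families $\cV_n$ as in \S\ref{sthree}(a). The members of $\cV_n$ are
disjoint, so $A(\cV_n)$ is the open set $V_n:=\bigcup\cV_n$. A choice of
refinement gives a map $V_n\to A(\cU_n)$. By descent, the join of two open sets
is their union, and the colimit of an increasing sequence of open sets is its
union. Therefore $J(\cV)\simeq 1$, and $J(\cV)\to J(\cU)$ is the required
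section.
\end{proof}

\subsection{The resolution}

\begin{defn}\label{dnested}
A \emph{nested cover} of $X$ consists of open covers $(U_i^r)_{i\in I}$, for
$r\in\bN\cup\{\infty\}$, such that $(U_i^0)$ is locally finite and
$$
U_i^\infty\subseteq U_i^{r+1}\subseteq\overline{U_i^{r+1}}\subseteq U_i^r
\qquad\text{for all }i\in I,\ r\in\bN~.
$$
\end{defn}

Every open cover of a paracompact space is refined by $(U_i^0)$ for some nested
cover. Indeed, take a locally finite refinement $(U_i^0)$ and an open cover
$(U_i^\infty)$ with $\overline{U_i^\infty}\subseteq U_i^0$, and insert the other
sets by normality.

\begin{prop}\label{presolve}
Let $X$ be paracompact, and let $F\in\Sh(X)$ have contractible stalks. Then there
is a sequence $\cU$ of open covers of $X$ with a map $J(\cU)\to F$.
\end{prop}

\begin{proof}
We construct nested covers $(U^r_{n,i})_{i\in I_n}$ by induction on $n\geq0$.
Write
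$$
A_n^r:=\coprod_{i\in I_n}U^r_{n,i}~,\qquad
J_n^r:=A_0^r\star\dots\star A_n^r~,\qquad J_{-1}^r:=\emptyset~.
$$
At the same time we construct maps $\phi_n\colon J_n^n\to F$, such that $\phi_n$
and $\phi_{n-1}$ have homotopic restrictions to $J_{n-1}^n$.

Suppose that this has been done below $n$. We claim that every $x\in X$ has an
open neighbourhood $W$ such that the composite
\begin{equation}\tag{$*$}
J^n_{n-1}\times W\longrightarrow J^{n-1}_{n-1}\xrightarrow{\ \phi_{n-1}\ }F
\end{equation}
factors, up to homotopy, through the projection to $W$. For $n=0$ this just says
that $F$ has a section near $x$.

For $n\geq1$ and $k<n$, let $I_k(x)$ be the finite set of $i\in I_k$ with
$x\in\overline{U^n_{k,i}}$. By local finiteness we can choose $W$ so that, for
all $k<n$,
$$
W\subseteq U^{n-1}_{k,i}\ \text{ if } i\in I_k(x)~,\qquad
W\cap U^n_{k,i}=\emptyset\ \text{ if } i\notin I_k(x)~.
$$
Over $W$, the map $A^n_k\to A^{n-1}_k$ then factors through the constant sheaf on
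$I_k(x)$. Hence $J^n_{n-1}\to J^{n-1}_{n-1}$ factors over $W$ through the
constant sheaf on the \emph{finite} complex
$K:=I_0(x)\star\dots\star I_{n-1}(x)$. Composing with $\phi_{n-1}$ gives a map
$\ul{K}|_W\to F|_W$, that is, a map of spaces $K\to F(W)$. The stalk $F_x$ is a
contractible filtered colimit of the spaces $F(W)$, and $K$ is finite, so this
map becomes null-homotopic after shrinking $W$. This proves the claim.

Choose a nested cover $(U^r_{n,i})_{i\in I_n}$ refining the cover by these sets
$W$. Since
$$
J^n_{n-1}\times A^n_n=\coprod_{i\in I_n}J^n_{n-1}\times U^n_{n,i}~,
$$
the homotopies just obtained show that the restriction of $\phi_{n-1}$ to this
product factors through $A^n_n$. This yields a map $\phi_n$ from the pushout
$J^n_n=J^n_{n-1}\star A^n_n$, extending $\phi_{n-1}|_{J^n_{n-1}}$, and completes
the induction.

Finally, let $\cU_n:=(U^\infty_{n,i})_{i\in I_n}$. The restrictions of the
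$\phi_n$ to the sheaves $J^\infty_n$ are compatible up to homotopy, so they
extend to the sequential colimit $J(\cU)$.
\end{proof}

\section{Hypercompleteness and property C}\label{sC}

We now prove Theorem A. Lemma \ref{ljoin} and Proposition \ref{presolve} provide
global sections in the presence of property C. It remains to localize this
statement, and to recover disjoint refinements from sections.

\subsection{From refinements to equivalences}

\begin{lemma}\label{lcozero}
If $X$ has property C, so does each cozero set $U\subseteq X$.
\end{lemma}

\begin{proof}
Write $U=\bigcup_mZ_m$ with each $Z_m$ closed in $X$, and partition $\bN$ into
infinite sets $N_m$. Let $(\cU_n)$ be a sequence of open covers of $U$. For each
$m$, apply property C to the covers $\cU_n\cup\{X\setminus Z_m\}$ of $X$, with
$n\in N_m$. From each resulting family $\cV_n$, discard the sets which lie in no
member of $\cU_n$. The discarded sets miss $Z_m$, so the remaining ones still
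cover $Z_m$. Letting $m$ vary, we obtain a cover of $U$.
\end{proof}

\begin{prop}\label{psufficient}
A paracompact space with property C is hypercomplete.
\end{prop}

\begin{proof}
Let $u\colon F\to G$ be an equivalence on stalks, let $U\in\cB$, and let
$s\in G(U)$. The pullback of $u$ along $s$ is a sheaf on $U$ with contractible
stalks. The space $U$ is paracompact by (S2), and has property C by Lemma
\ref{lcozero}. So this sheaf has a global section, by Proposition \ref{presolve}
and Lemma \ref{ljoin}(b). Thus $F(U)\to G(U)$ is surjective on components.

The same applies to the iterated diagonals of $u$, which are also equivalences on
stalks. A map of spaces which is surjective on components, together with all its
iterated diagonals, is an equivalence. Hence $F(U)\simeq G(U)$ for all
$U\in\cB$, and $u$ is an equivalence by (S2).
\end{proof}

\subsection{From sections to refinements}

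\begin{lemma}\label{lsections}
Let $X$ be paracompact and $E\to X$ continuous. For $W\in\cB$, let $\Gamma_E(W)$
be the Kan complex whose $k$-simplices are the continuous maps
$W\times\Delta^k\to E$ over $X$. Then $\Gamma_E$ is a sheaf on $\cB$.
\end{lemma}

This is known (cf.\ \cite[\S 7.1.3]{HTT}); a proof is given in the Appendix.

\begin{prop}\label{pnecessary}
Let $X$ be paracompact, and suppose that every sheaf on $X$ with contractible
stalks has a global section. Then $X$ has property C.
\end{prop}

\begin{proof}
Let $\cU_n=(U_{n,i})_{i\in I_n}$ be open covers, and let $\Lambda$ be the set of
pairs $(n,i)$ with $i\in I_n$. Let $E$ be the subspace of
$X\times\ell^1(\Lambda)$ consisting of the pairs $(x,t)$ such that:
\begin{enumerate}
\item[(i)] all $t_{n,i}\geq0$, and their sum is $1$;
\item[(ii)] for each $n$, at most one $t_{n,i}$ is non-zero;
\item[(iii)] if $t_{n,i}\neq0$, then $x\in U_{n,i}$.
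\end{enumerate}
By Lemma \ref{lsections} and (S2), $\Gamma_E$ extends to a sheaf on $X$.

We show that its stalk at any $x$ is contractible. Let $K$ be a finite complex,
possibly empty, and let $s\colon W\times K\to E$ be a map over $X$, where
$x\in W\in\cB$. By compactness, there is an $N$ such that the continuous function
$\sum_{n\leq N}\sum_it_{n,i}$ is positive along $s(\{x\}\times K)$. After
shrinking $W$, it is positive along all of $s$, and $W\subseteq U_{N+1,j}$ for
some $j$.

Let $s'$ be obtained from $s$ by setting the coordinates with $n>N$ equal to zero
and rescaling to restore (i). The linear homotopy from $s$ to $s'$ stays in $E$,
since it creates no new non-zero coordinates. The linear homotopy from $s'$ to
the basis vector indexed by $(N+1,j)$ also stays in $E$. Thus every map
$K\to\Gamma_E(W)$ factors through a point, up to homotopy, after shrinking $W$.
So the stalk is contractible.

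By hypothesis, $E\to X$ therefore has a continuous section $x\mapsto(x,t(x))$.
Let $V_{n,i}$ be the open set on which $t_{n,i}>0$. These sets cover $X$ by (i),
they are disjoint for fixed $n$ by (ii), and $V_{n,i}\subseteq U_{n,i}$ by (iii).
\end{proof}

\begin{thm}\label{tmain}
For a paracompact space $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is hypercomplete.
\item[(b)] $J(\cU)$ has a global section for every sequence $\cU$ of open covers.
\item[(c)] Every sheaf on $X$ with contractible stalks has a global section.
\item[(d)] $X$ has property C.
\end{enumerate}
\end{thm}

\begin{proof}
Lemma \ref{ljoin}(a) shows that (a) implies (b). The implications from (b) to
(c), from (c) to (d), and from (d) to (a) are Propositions \ref{presolve},
\ref{pnecessary} and \ref{psufficient}, respectively.
\end{proof}

\begin{corollary}\label{clc}
A locally compact Hausdorff space is hypercomplete if and only if each of its
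compact subspaces has property C.
\end{corollary}

\begin{proof}
Hypercompleteness passes to closed and to open subspaces, since $i_*$ (for a
closed inclusion $i$) and $j_!$ (for an open inclusion $j$) are fully faithful
and preserve stalkwise equivalences. Moreover, a space covered by hypercomplete
open sets is hypercomplete, because being an equivalence of sheaves is a local
condition. Now apply Theorem \ref{tmain} to the compact subspaces.
\end{proof}

\section{Sheaves of spectra}\label{sspectra}

The resolution of Section \ref{sres} also yields a criterion for stable
hypercompleteness. Throughout this section $X$ is compact.

\subsection{A criterion}

\begin{notation}\label{nspectra}
Let $\Sh(X;\Sp)$ denote the sheaves of spectra on $X$. We write $\bS_U$ for the
suspension spectrum $\Sigma^\infty_+U$ of an open set $U$; it is the extension by
zero of the constant sphere sheaf on $U$. The standard $t$-structure on
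$\Sh(X;\Sp)$ has as its connective objects the sheaves with connective stalks,
and these are generated by the $\bS_U$ under colimits and extensions
\cite[\S 1.3.2]{SAG}.

For $Z\subseteq X$ closed, we have
$$
\pi^n_s(X,Z):=\pi_{-n}\Gamma(X,\bS_{X\setminus Z})~\cong~
\colim_k\,[\Sigma^k(X/Z),S^{n+k}]_*~,
$$
by (S3) applied to $X/Z$ and $QS^n$. These are the \v{C}ech stable cohomotopy
groups. In particular, $\pi^n_s(X)=[X,QS^n]$.
\end{notation}

\begin{prop}\label{pstable}
The space $X$ is stably hypercomplete if and only if the map
$\Sigma^\infty_+J(\cU)\to\bS_X$ is an equivalence for every sequence $\cU$ of
open covers. In particular, this holds if $X$ has property C.
\end{prop}

\begin{proof}
The map is an equivalence on stalks by Lemma \ref{ljoin}(a), so the condition is
necessary.

Conversely, assume the condition. Let $F$ have zero stalks, and let
$s\colon\bS_X\to F$. The sheaf of paths from $s$ to $0$ in $\Omega^\infty F$ has
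contractible stalks, so by Proposition \ref{presolve} it receives a map from some
$J(\cU)$. This says that $s$ becomes null on $\Sigma^\infty_+J(\cU)$, so $s$ is
null. Applying this to all shifts of $i_*i^*F$, for each closed inclusion
$i\colon Z\to X$, we find that $\Gamma(Z,F)=0$. Hence $F=0$ by (S4).

If $X$ has property C, then $J(\cU)\simeq1$ by Theorem \ref{tmain}.
\end{proof}

\subsection{Essential maps to cubes}

\begin{defn}\label{deuler}
Let $I=[0,1]$. For a map $f\colon X\to I^N$, put $Z_f:=f^{-1}(\partial I^N)$. We
call $f$ \emph{inessential} if $f|_{Z_f}$ extends to a map $X\to\partial I^N$. We
write $e(f)\in\pi^N_s(X,Z_f)$ for the stable class of the induced map
$\bar f\colon X/Z_f\to I^N/\partial I^N=S^N$.
\end{defn}

The next lemma belongs to the classical theory of products of essential maps; we
prove the form that we need.

\begin{lemma}\label{leuler}
If $e(f)=0$, there is a $k$ such that $(f,g)\colon X\to I^{N+k}$ is inessential
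for every $g\colon X\to I^k$.
\end{lemma}

\begin{proof}
Suppose first that $\bar f$ is itself null-homotopic. We show that
$h:=f\times\mathrm{id}\colon X\times I\to I^{N+1}$ is inessential. Collapsing the
contractible subcomplex $(\partial I^N\times I)\cup(I^N\times\{1\})$ gives a
homotopy equivalence $q\colon\partial I^{N+1}\to S^N$. On
$Z_h=(Z_f\times I)\cup(X\times\partial I)$, the map $qh$ is given by $\bar f$ on
$X\times\{0\}$, and is constant on the rest. A pointed null-homotopy of $\bar f$
is thus an extension of $qh|_{Z_h}$ to $X\times I$. By the homotopy extension
theorem, $h|_{Z_h}$ extends as well.

In general, $\Sigma^{k-1}\bar f$ is null-homotopic for some $k\geq1$, and this is
the map induced by $f\times\mathrm{id}_{I^{k-1}}$. So
$f\times\mathrm{id}_{I^k}$ is inessential by the first case. It remains
inessential after composing with $(\mathrm{id},g)\colon X\to X\times I^k$.
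\end{proof}

\begin{prop}\label{pwid}
If $X$ is stably hypercomplete, it is weakly infinite-dimensional.
\end{prop}

\begin{proof}
Given pairs $(Z_n,Z'_n)_{n\geq1}$ of disjoint closed sets, choose
$f_n\colon X\to I$ equal to $0$ on $Z_n$ and to $1$ on $Z'_n$. Let
$U_n:=f_n^{-1}(0,1)$, so that $e(f_n)$ is a map $\bS_X\to\Sigma\bS_{U_n}$.
Tensoring successively with these maps gives a sequence
$$
\bS_X=T_0\to T_1\to T_2\to\cdots~,\qquad
T_N:=\Sigma^N\bS_{U_1\cap\dots\cap U_N}~.
$$
The composite $\bS_X\to T_N$ is $\pm e(f_1,\dotsc,f_N)$, since both classes are
pulled back from generators of $\pi^N_s(I^N,\partial I^N)\cong\bZ$.

The stalks of $T_N$ are $N$-connective, so $\colim_NT_N$ has zero stalks, and is
therefore zero. By (S4), $e(f_1,\dotsc,f_N)=0$ for some $N$. By Lemma
\ref{leuler}, $(f_1,\dotsc,f_M)$ is inessential for some $M$. Let
$(g_1,\dotsc,g_M)\colon X\to\partial I^M$ be a corresponding extension. Then
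$g_n$ is $0$ on $Z_n$ and $1$ on $Z'_n$, so $g_n^{-1}(1/2)$ separates these two
sets. The $M$ separating sets so obtained have empty intersection.
\end{proof}

\section{A compactum which is only stably hypercomplete}\label{sexample}

We construct a space as an inverse limit of polyhedra. At each step we solve one
extension problem with values in some $QS^n$, while keeping a fixed map to a
finite complex essential (that is, not null-homotopic).

\subsection{Maps out of multi-simplicial groupoids}

We use Miller's theorem \cite[Theorem A]{Mi} in the following form: if $\pi$ is a
locally finite discrete group and $Y$ is a connected finite CW complex, then the
inclusion of the constant maps $Y\to\Map(B\pi,Y)$ is a weak equivalence.

\begin{lemma}\label{lgroupoid}
Let $G$ be an $n$-fold simplicial groupoid, all of whose automorphism groups are
locally finite. Let $\overline{\pi}_0G$ be the $n$-fold simplicial set obtained by
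taking components in each multi-degree. For every connected finite complex $Y$,
the map of realizations $BG\to B\overline{\pi}_0G$ induces a weak equivalence
$$
\Map(B\overline{\pi}_0G,Y)\longrightarrow\Map(BG,Y)~.
$$
\end{lemma}

\begin{proof}
For a single groupoid this is Miller's theorem, applied to each component. The
general case follows, since the realization is a homotopy colimit over the
multi-degrees.
\end{proof}

\begin{notation}\label{nY}
Let $Y:=S^4\cup_2e^5$. This is a $3$-connected finite complex with finite homology
groups in positive degrees, so all its homotopy groups are finite. For $n\geq2$,
let $K_n$ be a countable simplicial complex homotopy equivalent to $QS^n$.
\end{notation}

\begin{prop}[cf.\ \cite{McG}]\label{pmiller}
For $n\geq2$, the inclusion of the constant maps $Y\to\Map(K_n,Y)$ is a weak
equivalence.
\end{prop}

\begin{proof}
Segal's delooping construction \cite{Se2}, applied to the groupoid $\mathcal F$ of
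finite sets under disjoint union, gives an $n$-fold simplicial groupoid $G$ with
$G_{p_1,\dotsc,p_n}\simeq\mathcal F^{\,p_1\cdots p_n}$. By the
Barratt--Priddy--Quillen theorem \cite[\S 3]{Se2}, $BG\simeq QS^n$. The
automorphism groups in $G$ are finite, and $\overline{\pi}_0G$ is the $n$-fold bar
construction on the monoid $\bN$, whose realization is a $K(\bZ,n)$. By Lemma
\ref{lgroupoid}, we may therefore replace $K_n$ by $K(\bZ,n)$.

The map $K(\bQ/\bZ,n-1)\to K(\bZ,n)$ has fibre $K(\bQ,n-1)$, so it is an
isomorphism on cohomology with finite coefficients. Using the Postnikov tower of
$Y$, we see that it induces a weak equivalence on spaces of maps into $Y$.
Finally, $K(\bQ/\bZ,n-1)$ is the realization of the $(n-2)$-fold bar construction
on the one-object groupoid $\bQ/\bZ$. This is levelwise connected, with locally
finite automorphism groups, so Lemma \ref{lgroupoid} applies once more.
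\end{proof}

\subsection{The inverse limit}

\begin{lemma}\label{lstep}
Let $L$ be a compact polyhedron, $h\colon L\to Y$ an essential map, $Z\subseteq L$
a closed set, and $g\colon Z\to K_n$ a map, with $n\geq2$. Then there is a compact
polyhedron $L'$ with a map $p\colon L'\to L$, such that $hp$ is essential and
$gp\colon p^{-1}(Z)\to K_n$ extends over $L'$.
\end{lemma}

\begin{proof}
The image of $g$ lies in a finite subcomplex, so $g$ extends to a neighbourhood of
$Z$. Triangulate $L$ so finely that the union $N$ of the closed simplices meeting
$Z$ lies in this neighbourhood. Let $M$ be the union of the closed simplices
missing $Z$, so that $L=M\cup N$. By the homotopy extension theorem we may change
$g$ by a homotopy, and so assume that $g\colon N\to K_n$ is piecewise linear.

Write $K_n$ as the union of an increasing sequence of finite subcomplexes $K^j$,
each containing $g(N)$, and set
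$$
W_j:=\operatorname{graph}(g)\cup(M\times K^j)~\subseteq~L\times K^j~,
\qquad W:=\bigcup_jW_j~.
$$
Each $W_j$ is a compact polyhedron. Let $p\colon W\to L$ be the first projection.
Since $M$ misses $Z$, the set $p^{-1}(Z)$ lies in the graph of $g$. Thus the second
projection extends $gp|_{p^{-1}(Z)}$.

The space $W$ is the homotopy pushout of $N\leftarrow M\cap N\to M\times K_n$,
while $L$ is that of $N\leftarrow M\cap N\to M$. By Proposition \ref{pmiller},
$\Map(M,Y)\to\Map(M\times K_n,Y)$ is a weak equivalence. Hence so is
$\Map(L,Y)\to\Map(W,Y)$, and $hp$ is essential on $W$.

The groups $\pi_1\Map(W_j,Y)$ are finite, so their $\lim^1$ is trivial. By the
Milnor sequence, $hp$ is therefore essential on some $W_j$, which we take for
$L'$.
\end{proof}

\begin{prop}\label{plimit}
There is a compact metrizable space $X$ such that:
\begin{enumerate}
\item[(a)] there is an essential map $X\to Y$;
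\item[(b)] $\pi^n_s(X)\to\pi^n_s(Z)$ is surjective for every closed $Z\subseteq X$
and every $n\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct an inverse sequence of compact polyhedra $L_i$, with maps
$p_{ij}\colon L_j\to L_i$ for $i\leq j$. Start with $L_0:=S^4$, and let
$h\colon L_0\to Y$ be the inclusion of the bottom cell.

Once $L_i$ is defined,  fix a triangulation of it. A \emph{problem at level $i$}
consists of a subcomplex $B$ of an iterated barycentric subdivision of $L_i$, an
integer $n\geq2$, and a homotopy class of maps $g\colon B\to K_n$. There are
countably many of these. Fix a schedule under which every problem at every level
$i$ is treated at some step $j\geq i$. At that step, apply Lemma \ref{lstep} to
$L_j$, the essential map $hp_{0j}$, the closed set $p_{ij}^{-1}(B)$, and the map
$gp_{ij}$, and call the result $L_{j+1}$.

Let $X:=\lim_iL_i$, with projections $p_i$. We use the continuity property
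$[\lim_iZ_i,K]=\colim_i[Z_i,K]$, valid for an inverse sequence of compact spaces
$Z_i$ and a CW complex $K$ (see \cite[Ch.~I, \S 5]{MS}). Since all the maps
$hp_{0j}$ are essential, so is $hp_0$. This proves (a).

For (b), let $g\colon Z\to K_n$. As $Z=\lim_ip_i(Z)$, we have $g\simeq g'p_i$ for
some $i$ and some $g'\colon p_i(Z)\to K_n$. The map $g'$ extends to a
neighbourhood of $p_i(Z)$, and hence to a subcomplex $B\supseteq p_i(Z)$ of an
iterated barycentric subdivision. This is a problem at level $i$. If it is treated
at step $j$, the solution on $L_{j+1}$, composed with $p_{j+1}$, extends $g$ up to
homotopy.
\end{proof}

\subsection{Sheaves on the limit}

For the rest of this section, $X$ is the space of Proposition \ref{plimit}.

\begin{lemma}\label{lbound}
\ \begin{enumerate}
\item[(a)] $\pi^n_s(X,Z)=0$ for all closed $Z\subseteq X$ and all $n\geq3$.
\item[(b)] Let $F\in\Sh(X;\Sp)$ be connective. Then $\Gamma(Z,F)$ is
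$(-2)$-connective for $Z$ closed, and $\Gamma(U,F)$ is $(-3)$-connective for $U$
open.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\alpha\in\pi^n_s(X)$. Since $\pi^n_s$ of a point is zero, $\alpha$
vanishes on a closed neighbourhood of each point. Suppose that it vanishes on
closed sets $Z'$ and $Z''$. Then its restriction to $Z'\cup Z''$ is in the image of
the Mayer--Vietoris boundary map from $\pi^{n-1}_s(Z'\cap Z'')$. That map is zero,
because every class on $Z'\cap Z''$ extends over $X$ by Proposition
\ref{plimit}(b). So $\alpha$ vanishes on $Z'\cup Z''$, and by compactness
$\alpha=0$. The claim now follows from Proposition \ref{plimit}(b) and the exact
sequence
$$
\pi^{n-1}_s(X)\to\pi^{n-1}_s(Z)\to\pi^n_s(X,Z)\to\pi^n_s(X)=0~.
$$

(b) By (a), $\Gamma(X,\bS_U)$ is $(-2)$-connective for every open $U$. The functor
$\Gamma(X,-)$ is exact and preserves filtered colimits, so it preserves all
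colimits. Hence it takes every connective sheaf to a $(-2)$-connective spectrum,
by \S\ref{nspectra}. Applying this to $i_*i^*F$ gives the claim for closed sets. An
open set is $\sigma$-compact, so by (S4) the spectrum $\Gamma(U,F)$ is a sequential
limit of $(-2)$-connective spectra, and is thus $(-3)$-connective.
\end{proof}

\begin{thm}\label{texample}
The compact metrizable space $X$ has the following properties:
\begin{enumerate}
\item[(a)] Its stable cohomotopy dimension and its integral cohomological
dimension are at most $2$.
\item[(b)] It is stably hypercomplete, and weakly infinite-dimensional.
\item[(c)] It is not hypercomplete, does not have property C, and has infinite
covering dimension.
\end{enumerate}
\end{thm}

\begin{proof}
(a) This is Lemma \ref{lbound}(a), together with Lemma \ref{lbound}(b) for the
sheaves $H\bZ\otimes\bS_U$.

(b) If $F$ has zero stalks, all its shifts are connective. By Lemma
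\ref{lbound}(b), $\Gamma(U,F)=0$ for all $U$, so $F=0$. Now apply Proposition
\ref{pwid}.

(c) Let $G_k$ be the constant sheaf on the $k$-th Postnikov section $P_kY$, so that
$G_3=1$, and let $G:=\lim_kG_k$. For $k\geq4$, the map $G_k\to G_{k-1}$ is a base
change of $1\to B_k$, where $B_k$ is the constant sheaf on $K(\pi_kY,k+1)$. This is
the underlying sheaf of spaces of a $(k+1)$-connective sheaf of spectra. By Lemma
\ref{lbound}(b), $B_k(U)$ is $(k-2)$-connective for every open $U$. Therefore
$G_k(U)\to G_{k-1}(U)$ is $(k-3)$-connective, and the Milnor sequence shows that
\begin{equation}\tag{$**$}
G(U)\longrightarrow G_k(U)\quad\text{is $(k-2)$-connective for all $k\geq3$ and
all $U$.}
\end{equation}

Passing to the stalk at $x$, we see that $G_x\to P_kY$ is $(k-2)$-connective. Since
$k$ is arbitrary, the natural map $\ul{Y}\to G$ is an equivalence on all stalks.
However, $G(X)$ is connected, by $(**)$ with $k=3$, whereas
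$\pi_0\Gamma(X,\ul{Y})=[X,Y]$ has at least two elements, by (S3) and Proposition
\ref{plimit}(a). So $X$ is not hypercomplete.

By Theorem \ref{tmain}, $X$ does not have property C. Hence it is not
finite-dimensional, or even countable-dimensional (\S\ref{sthree}).
\end{proof}

\section{Applications and further directions}\label{sappl}

Theorem \ref{tmain} turns results of infinite-dimensional topology into results
about $\infty$-topoi. For instance, every countable-dimensional metrizable space is
hypercomplete, and no strongly infinite-dimensional metrizable space is. We give
one further consequence.

\subsection{Products of hypercomplete $\infty$-topoi}

Van Mill and Pol \cite{vMP} constructed a separable, completely metrizable space
with property C whose square is strongly infinite-dimensional. To use it we need
the following well-known fact about locales.

\begin{lemma}\label{lpolish}
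If $E$ is separable and completely metrizable, then $\Sh(E\times E)$ is the product
of two copies of $\Sh(E)$ in the $\infty$-category of $\infty$-topoi.
\end{lemma}

\begin{proof}
The functor $\Sh$ from locales to $\infty$-topoi is a right adjoint
\cite[\S 6.4.5]{HTT}, so it suffices to show that $E\times E$ is also the product in
locales.

First, a countable intersection $S$ of open sublocales $U_n$ of a compact space is
spatial. Indeed, the closure of a non-empty closed sublocale of $S$ is a non-empty
compact space in which each $U_n$ is dense. By Baire's theorem, the closed sublocale
therefore has a point. A regular locale in which every non-empty closed sublocale
has a point is spatial.

Now write $E=\bigcap_nU_n$, with each $U_n$ open in the Hilbert cube $Q$. By the
above, this is also the intersection in locales. The localic square of $Q$ is the
space $Q\times Q$, by compactness. So the localic square of $E$ is the intersection
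of the open sublocales $U_n\times U_n$ of $Q\times Q$, which is again spatial.
\end{proof}

\begin{thm}\label{tproduct}
There is a hypercomplete $\infty$-topos whose product with itself is not
hypercomplete.
\end{thm}

\begin{proof}
Let $E$ be the space of \cite{vMP}. It has property C, and $E\times E$ does not,
since it is strongly infinite-dimensional. By Theorem \ref{tmain}, $\Sh(E)$ is
hypercomplete and $\Sh(E\times E)$ is not. Now apply Lemma \ref{lpolish}.
\end{proof}

\subsection{Further directions}

\begin{point}{Two-element covers}
For compact spaces we have the implications
$$
\text{property C}~\Longrightarrow~\text{stably hypercomplete}~\Longrightarrow~
\text{weakly infinite-dimensional}~,
$$
and Theorem \ref{texample} shows that the first cannot be reversed. We do not know
whether the second can. The criterion of Proposition \ref{pstable} involves all
sequences of open covers, while the proof of Proposition \ref{pwid} only uses the
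two-element covers $\{f_n<1\}$, $\{f_n>0\}$.
\end{point}

\begin{point}{Other spaces}
The proof of Proposition \ref{presolve} depends on shrinking covers, which is not
possible in spectral spaces or in general sites. There, one should expect the cover
in each direction to depend on the earlier ones, as it does in a general
homotopically discrete $n$-fold groupoid. It would be interesting to find the
corresponding form of property C.
\end{point}

\section*{Appendix: Descent for spaces of sections}

We prove the statement used in Section \ref{sC}. The argument is that of Segal
\cite[\S 4]{Se1}, carried out over $X$.

\begin{lemmaa}[\ref{lsections}]
If $X$ is paracompact and $E\to X$ is continuous, then $\Gamma_E$ is a sheaf on
$\cB$.
\end{lemmaa}

\begin{proof}
Let $(W_i)_{i\in I}$ be a cover of $W\in\cB$ by members of $\cB$. For a non-empty
finite set $\sigma\subseteq I$, let $W_\sigma:=\bigcap_{i\in\sigma}W_i$, and let
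$\Delta^\sigma$ be the topological simplex spanned by $\sigma$. We must show that
$\Gamma_E(W)\to\operatorname{holim}_\sigma\Gamma_E(W_\sigma)$ is a weak equivalence.

Let $M$ be the space obtained by gluing the products $W_\sigma\times\Delta^\sigma$
along the maps
$$
W_\sigma\times\Delta^\sigma\longleftarrow W_\tau\times\Delta^\sigma
\longrightarrow W_\tau\times\Delta^\tau\qquad(\sigma\subseteq\tau)~.
$$
By the Bousfield--Kan formula, the homotopy limit is the Kan complex whose
$k$-simplices are the maps $M\times\Delta^k\to E$ over $X$. So it suffices to show
that the projection $q\colon M\to W$ is a homotopy equivalence over $W$.

Since $W$ is paracompact, it has a partition of unity $(\psi_i)_{i\in I}$ whose
supports form a locally finite family, with
$\operatorname{supp}\psi_i\subseteq W_i$. For $x\in W$, let $\tau$ be the finite set
of $i$ with $x\in\operatorname{supp}\psi_i$. Then $x$ has a neighbourhood in $W_\tau$
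on which all the other $\psi_i$ vanish. On this neighbourhood, the formula
$s(y):=(y,(\psi_i(y))_i)$ defines a continuous map to $W_\tau\times\Delta^\tau$.
Thus $s$ is a continuous section of $q$.

The linear homotopy from the identity of $M$ to $sq$ commutes with $q$. Its
restriction to $W_\sigma\times\Delta^\sigma\times[0,1]$ factors continuously, near
each $x\in W_\sigma$, through $W_{\sigma\cup\tau}\times\Delta^{\sigma\cup\tau}$.
Since taking the product with $[0,1]$ preserves quotient maps, this homotopy is
continuous.
\end{proof}

\end{document}
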